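# Computational complexity of the stationary Navier–Stokes equations at large Reynolds numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the stationary Navier–Stokes equations on the three-dimensional torus, with prescribed mean velocity and no smallness assumption on the data. Computing an approximate solution is shown to be PPAD-complete, with the Reynolds number written in unary. Hence no discretization and no solver has cost polynomial in the Reynolds number, unless all of PPAD is solvable in polynomial time. Deciding whether the solution is unique is coNP-hard, and counting the solutions is #P-hard. The proofs construct explicit forces for which the entire set of stationary solutions is described by the fixed points of a prescribed finite network. The lower bound also applies to the nonlinear systems of globally divergence-free HDG methods.

## 1. Introduction

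Let $\Omega=(\mathbb R/2\pi\mathbb Z)^3$. Given a mean velocity $m\in\mathbb R^3$ and a body force $f$ of zero mean, we seek a velocity $m+u$ and a pressure $p$ such that

$$
-\nu\Delta u+(m+u)\cdot\nabla u+\nabla p=f,\qquad \nabla\cdot u=0,\qquad \int_\Omega u=0. \tag{1.1}
$$

Here $\nu>0$ is the viscosity. A weak solution exists for all data. It is unique under the smallness condition

$$
(\mathcal N/\nu^2)\,\|f\|_*<1, \tag{1.2}
$$

where $\mathcal N$ is the norm of the trilinear form and $\|\cdot\|_*$ is the dual norm [11].

Much of the numerical analysis of stationary flows rests on (1.2). For no-slip boundary conditions, Chen and Xie [3] proved that their globally divergence-free hybridizable discontinuous Galerkin (HDG) methods inherit this condition on fine meshes, and they derived optimal error estimates from it. The same condition makes the Picard iteration a contraction.

Without (1.2), the theory is local or qualitative. The solution set is finite for generic forces [8], and nonsingular solutions are approximated by discrete ones [2]. Accelerated iterations often work well beyond the range of the contraction argument [16]. Two basic questions remain.

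1. Is there a method that always computes a stationary flow, at a cost polynomial in the Reynolds number?
2. Can (1.2) be replaced by an efficiently checkable condition that is necessary and sufficient for uniqueness?

We show that both answers are negative, under standard hypotheses of complexity theory.

Several earlier works embed finite-dimensional systems in fluid equations. The closest are those of Vakulenko [21, 22], who realized arbitrary vector fields on invariant manifolds of convection models, and of Tao [18] and Torres de Lizaur [19], who treated the Euler equations on high-dimensional manifolds. Recent preprints establish a chaotic invariant set for a Kolmogorov flow [23], and encode Turing machines in particle paths of forced Navier–Stokes flows [14]. These results describe particular solutions or invariant sets. A lower bound for solvers needs more: a solver may return any solution, so every solution must carry the encoded information.

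Our analysis has the following features.

- For any real matrix $G$, we construct data of polynomial size for which **every** approximate solution of (1.1) yields an approximate solution of $y_j=1/(1+(Gy)_j^2)$. If the solutions of this finite system are well conditioned, they are in bijection with the solutions of (1.1).
- The approximate solution of (1.1) is PPAD-complete. To our knowledge, this is the first complexity classification of the stationary problem.
- Uniqueness is coNP-hard, counting is #P-hard, and the number of solutions can be exponential in a power of the Reynolds number.
- Solving the HDG equations of [3], posed on periodic meshes of polynomial size, is PPAD-hard.

The key step is a nonlinear change of unknown that averages out an oscillating force. Its error is at most a small multiple of the norm of the new unknown, on the whole energy space (Theorem 3.4). This excludes unwanted large solutions.

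Three known ideas enter the construction. The feedback of a travelling small-scale force on the large scales is the anisotropic kinetic alpha effect of Frisch, She and Sulem [9, 17]. The algebra of Beltrami waves is used as by De Lellis and Székelyhidi [4]. The restriction to the kernel of a strong dispersive operator is familiar from rotating fluids [1].

The periodic setting and a nonzero mean velocity are essential to our proof. We make no claim for no-slip boundaries, for $m=0$, or in two dimensions. The results concern the worst case, and the polynomial exponents are large and not optimized.

The paper is arranged as follows. Section 2 states the results and defines the data. Section 3 proves the global stability estimate. Section 4 estimates the error of the reduction to a finite network. Section 5 treats existence and local uniqueness. Section 6 proves the complexity theorems, and Section 7 applies them to the HDG scheme.

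## 2. Formulations and main results

### 2.1. Notation

The measure on $\Omega$ has total mass one. We write $\|\cdot\|_{0,p}$ for the $L^p$ norm, and $\|\cdot\|_0$ and $(\cdot,\cdot)$ for the $L^2$ norm and inner product. For fields of zero mean, $|v|_s^2=\sum_{\xi\ne0}|\xi|^{2s}|\hat v(\xi)|^2$.

Let $V$ be the space of real, divergence-free $H^1$ fields of zero mean, with norm $|\cdot|_1$. Forces and residuals are regarded as elements of $V'$, so gradients are discarded and the dual norm is $|\cdot|_{-1}$. The subspace $V_J$ consists of the fields with frequencies $|\xi|\le J$, and $P_J$ is the orthogonal projection onto it. Hölder's and Sobolev's inequalities give

$$
|u\cdot\nabla v|_{-1}\le\|u\|_{0,4}\|v\|_{0,4},\qquad |u\cdot\nabla v|_{-1/2}\lesssim|u|_1|v|_1\qquad\forall u,v\in V. \tag{2.1}
$$

Here and below, the constants in $\lesssim$, $O(\cdot)$ and $C$ are absolute. The maximum norm on $\mathbb R^n$ is $|\cdot|_\infty$, and $\|G\|$ is the induced matrix norm.

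The residual of (1.1) is

$$
\mathcal F(u):=-\nu\Delta u+(m+u)\cdot\nabla u-f\in V'.
$$

A solution $u$ is *nonsingular* if $\mathcal F'(u):V\to V'$ is invertible. This operator is Fredholm of index zero, so injectivity suffices.

### 2.2. Basic results from complexity theory

PPAD is the class of search problems introduced in [15]. It contains the approximation of Brouwer fixed points and of Nash equilibria. We use the following results.

**(C1)** [7] Finding $y$ with $|y-T(y)|_\infty\le\varepsilon$ belongs to PPAD when $T$ is a self-map of a rational cube that is computable in polynomial time and has a polynomially bounded Lipschitz constant.

**(C2)** [5] The following problem, Pure-Circuit, is PPAD-complete. One is given a set of nodes, each of which is an output of exactly one gate. The task is to assign values in $\{0,1,\perp\}$ to the nodes so that all gates are satisfied.

- A NOR gate has two inputs and one output. If both inputs are $0$, the output is $1$. If some input is $1$, the output is $0$.
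- A PURIFY gate has one input and two outputs. At least one output lies in $\{0,1\}$. If the input lies in $\{0,1\}$, both outputs equal it.

**(C3)** An *exact cover* of a finite set by a given family of subsets is a subfamily that partitions the set. For subsets of size three, deciding whether one exists is NP-complete [10]. For subsets of size two, counting exact covers includes computing the permanent of a 0–1 matrix, and is #P-hard [20].

### 2.3. Main results

**Problem SNS.** An instance consists of an integer $R\ge2$ written in unary, a vector $m\in\mathbb Q^3$ with $|m|\le1$, and a force $f\in V_R$ with rational Fourier coefficients and $\|f\|_0\le1$. Put $\nu=1/R$. The task is to find a trigonometric polynomial $u\in V$ with rational coefficients such that $|\mathcal F(u)|_{-1}\le\nu^3$.

Thus polynomial time means time polynomial in the Reynolds number $R$ and in the length of the coefficients.

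**Theorem 2.1.** *SNS is PPAD-complete. For the same instances, it is PPAD-hard to compute a trigonometric polynomial within $L^2$ distance $\nu$ of some weak solution.*

**Theorem 2.2.** *Let $k\in\{2,3\}$. Consider a family of $k$-element subsets of a set with $kt$ elements, $t\ge1$, and let $\mathcal C$ be its number of exact covers. One can compute in polynomial time an instance of SNS for which (1.1) has exactly*

$$
1+2^t\,\mathcal C
$$

*weak solutions, all nonsingular. The same holds for every force within distance $\nu^3$ of $f$ in $V'$.*

**Corollary 2.3.** *Deciding whether (1.1) has a unique solution is coNP-hard, and counting its solutions is #P-hard. There is $\gamma>0$ such that, for arbitrarily large $R$, some instance has at least $2^{R^\gamma}$ nonsingular solutions.*

*Proof.* The first two claims follow from (C3). For the third, apply Theorem 2.2 to $t$ disjoint pairs. ∎

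In particular, unless NP = coNP, uniqueness cannot always be certified by a proof that is checkable in polynomial time.

Both theorems follow from a realization theorem. Dividing $u$ and $m$ by $\nu$, and $f$ by $\nu^2$, reduces (1.1) to the case $\nu=1$. **We use these units from now on.** An instance then satisfies $|m|\le R$ and $\|f\|_0\le R^2$. The residual tolerance becomes $1/R$, and the $L^2$ tolerance becomes $1$.

For $G\in\mathbb R^{n\times n}$, define

$$
\phi(z):=\frac1{1+z^2},\qquad \Phi(y):=\big(\phi((Gy)_j)\big)_{j=1}^n .
$$

We call $G$ *$\Lambda$-regular* if distinct fixed points of $\Phi$ are at least $1/\Lambda$ apart, and every $y$ with $|y-\Phi(y)|_\infty\le1/\Lambda$ lies within $\Lambda|y-\Phi(y)|_\infty$ of a fixed point. Distances are taken in the maximum norm.

Let $\Lambda\ge\max\{\Lambda_0,n,\|G\|\}$ be an integer, where $\Lambda_0$ is a sufficiently large absolute constant. Set

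$$
F=\Lambda^7,\qquad P=\Lambda^9,\qquad \kappa=P^{64},\qquad\lambda=\kappa^8,\qquad A=\sqrt{8\kappa\lambda}. \tag{2.2}
$$

A velocity field $v$ is decoded by

$$
Y_j(v):=F^{-1}\int_\Omega v_1\cos jx_2,\qquad 1\le j\le n .
$$

Note that $|Y(v)|_\infty\le\|v\|_0/F$.

**Theorem 2.4 (Realization).** *Let $m$ and $f$ be given by (2.5) below.*

*(i) If $u\in V$ and $|\mathcal F(u)|_{-1}\le2P^{-12}$, then $|Y(u)-\Phi(Y(u))|_\infty\le P^{-9}$.*

*(ii) If $G$ is $\Lambda$-regular and $|g|_{-1}\le P^{-12}$, then the solutions of $\mathcal F(u)=g$ in $V$ are nonsingular and are in bijection with the fixed points of $\Phi$.*

### 2.4. Construction of the data

Write $s=x_1-x_2$, and define

$$
f_0:=2F\sum_{j=1}^nj^2\cos(jx_2)\,e_1,\qquad \beta:=\frac8F\sum_{j,l=1}^nj^2G_{jl}\cos(js)\cos(lx_2),
$$

$$
\alpha_1:=1+\frac{\beta}{2\kappa},\qquad\alpha_2:=1 .
$$

By (2.2),

$$
|f_0|_{-1}\le P,\qquad\|\beta\|_{C^2}\lesssim\Lambda^{-1}. \tag{2.3}
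$$

Let $\ell_1=(1,0,1)$ and $\ell_2=(0,1,1)$. Choose a real unit vector $n_j\perp\ell_j$, and put $h_j=n_j+\mathrm i\,\ell_j\times n_j/\sqrt2$. Then

$$
\mathrm i\,\ell_j\times h_j=\sqrt2\,h_j,\qquad \operatorname{Re}(h_j\otimes\bar h_j)=I-\tfrac12\ell_j\otimes\ell_j . \tag{2.4}
$$

For a pair $B=(B_1,B_2)$ of complex functions, define the potential

$$
\psi[B]:=\frac A{\sqrt2\,\lambda}\operatorname{Re}\sum_{j=1}^2B_jh_je^{\mathrm i\lambda\ell_j\cdot x}.
$$

With $W_0:=\operatorname{curl}\psi[\alpha]$, the data are

$$
m:=2\lambda e_3,\qquad f:=f_0-\Delta W_0+(m+W_0)\cdot\nabla W_0 . \tag{2.5}
$$

The force is a trigonometric polynomial with frequencies $O(\lambda)$, and $\|f\|_0\lesssim A\lambda^2$.

The two waves in $W_0$ will act on the rest of the flow as a strong dispersion, which leaves only three families of shear flows. Their interaction, driven by $f_0$, produces the function $\phi$. The modulation $\beta$ supplies the matrix $G$.

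## 3. Stability results

Throughout this section, $r\in V$ is arbitrary and $X:=|r|_1$. No bound on $X$ is assumed.

### 3.1. Basic results for the wave amplitudes

For $j=1,2$, introduce the scalar operator

$$
\mathcal A_{j,r}Z:=-\Delta Z+(m+r)\cdot\nabla Z+\big(2\lambda^2(1+\mathrm i)+\mathrm i\lambda\,\ell_j\cdot r\big)Z .
$$

Its sesquilinear form is bounded on $H^1$, with real part $\|\nabla Z\|_0^2+2\lambda^2\|Z\|_0^2$ on the diagonal. Hence $\mathcal A_{j,r}$ is invertible, and for $Z\in H^1$ and $g\in L^2$,

$$
\mathcal A_{j,r}Z=(\nabla+\mathrm i\lambda\ell_j)\cdot g\quad\Longrightarrow\quad\|\nabla Z\|_0+\lambda\|Z\|_0\lesssim\|g\|_0 . \tag{3.1}
$$

Define the amplitudes $B_j$, and the wave carried by the flow $m+r$, by

$$
\mathcal A_{j,r}B_j=\mathcal A_{j,0}\alpha_j,\qquad D_j:=B_j-\alpha_j,\qquad W[r]:=\operatorname{curl}\psi[B]. \tag{3.2}
$$

Thus $W[0]=W_0$. We also set

$$
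\rho(z):=\frac{1+\mathrm i}{1+\mathrm i\,(1+z/(2\lambda))},\qquad z\in\mathbb R .
$$

**Lemma 3.1.** *The amplitudes belong to $H^2$ and satisfy*

$$
\|B_j\|_{0,\infty}\lesssim1,\qquad \lambda\|D_j\|_{H^1}+\|\nabla^2D_j\|_0+\|\nabla D_j\|_{0,4}^2\lesssim X, \tag{3.3}
$$

$$
\|B_j-\alpha_j\,\rho(\ell_j\cdot r)\|_0\lesssim\lambda^{-5/4}X . \tag{3.4}
$$

*Proof.* We omit the index $j$. Put $M=\|\mathcal A_0\alpha\|_{0,\infty}/(2\lambda^2)\lesssim1$. Multiply (3.2) by $(1-M/|B|)_+\bar B$, integrate, and take real parts. The diffusion term is nonnegative. The convection term vanishes, because $m+r$ is divergence-free. Therefore

$$
\int_\Omega|B|\,(|B|-M)_+\le M\int_\Omega(|B|-M)_+ ,
$$

which gives $|B|\le M$.

Since $r\in L^6$, the equation gives $\Delta B\in L^{3/2}$, and hence $\nabla B\in L^3$. Using the equation again gives $B\in H^2$. Subtraction and differentiation yield

$$
\mathcal A_rD=-(\nabla+\mathrm i\lambda\ell)\cdot(\alpha r),\qquad
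\mathcal A_r\partial_lD=-(\nabla+\mathrm i\lambda\ell)\cdot(B\,\partial_lr+r\,\partial_l\alpha).
$$

By (3.1), $\lambda\|D\|_{H^1}+\|\nabla^2D\|_0\lesssim X$. The Gagliardo–Nirenberg inequality $\|\nabla D\|_{0,4}^2\lesssim\|D\|_{0,\infty}\|\nabla^2D\|_0$ completes (3.3).

Equation (3.2) can also be written as

$$
\big(2\lambda^2(1+\mathrm i)+\mathrm i\lambda\,\ell\cdot r\big)\big(B-\alpha\rho(\ell\cdot r)\big)=\Delta D-(m+r)\cdot\nabla D-r\cdot\nabla\alpha .
$$

The first factor has modulus at least $2\lambda^2$. Interpolation in (3.3) gives $\|\nabla D\|_{0,3}\lesssim\lambda^{-1/2}X$, so the right side has $L^2$ norm $O(X+\lambda^{-1/2}X^2)$. Since $B$ and $\alpha\rho$ are bounded,

$$
\|B-\alpha\rho(\ell\cdot r)\|_0\lesssim\lambda^{-2}X+\min\{1,\lambda^{-5/2}X^2\}.
$$

The inequality $\min\{1,z^2\}\le z$ for $z\ge0$ gives (3.4). ∎

**Lemma 3.2.** *Every $u\in V$ can be written as $u=W[r]+r$ with $r\in V$. Moreover, for all $r\in V$,*

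$$
\|W[r]-W_0\|_{0,4}\lesssim(A/\lambda)X . \tag{3.5}
$$

*Proof.* We have $W[r]-W_0=\operatorname{curl}\psi[D]$. Thus (3.3) and the embedding $H^1\subset L^4$ give (3.5). Using $\|D_j\|_0\lesssim1$, we also obtain

$$
|W[r]|_1\le CA\lambda+C(A/\lambda)X .
$$

Since $CA/\lambda\le1/2$, the map $r\mapsto u-W[r]$ sends a sufficiently large closed ball of $V$ into itself. This ball is convex and compact in $L^2$.

If $B'$ is associated with $r'$, then

$$
\mathcal A_{j,r'}(B_j'-B_j)=-(\nabla+\mathrm i\lambda\ell_j)\cdot\big((r'-r)B_j\big).
$$

By (3.1) and (3.3), the map is continuous in $L^2$. Schauder's theorem gives a fixed point. ∎

### 3.2. The averaged equation

**Lemma 3.3.** *Let $0\ne k\in\mathbb Z^3$, and let $H$ be a complex symmetric matrix with $Hk\in\mathbb Ck$. Then, for every scalar $\varphi\in H^1$,*

$$
\big|\nabla\cdot(\varphi He^{\mathrm i\lambda k\cdot x})\big|_{-1}\lesssim\lambda^{-1}|H|\,\|\nabla\varphi\|_0 .
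$$

*Proof.* Subtracting a multiple of $I$ from $H$ changes the expression by a gradient, so we may assume $Hk=0$. The Fourier coefficient at $\xi+\lambda k$ is then

$$
\mathrm i\hat\varphi(\xi)H(\xi+\lambda k)=\mathrm i\hat\varphi(\xi)H\xi .
$$

Use the second form for $|\xi|\le\lambda/2$ and the first otherwise. In both cases $|H(\xi+\lambda k)|\le2|H|\,|\xi+\lambda k|\,|\xi|/\lambda$. Parseval's identity finishes the proof. ∎

Put $\chi(z):=2\lambda(1-|\rho(z)|^2)$. Since $|\rho(z)|^2=2/(1+(1+z/(2\lambda))^2)$, we have

$$
|\chi(z)|\lesssim|z|,\qquad|\chi(z)-z|\lesssim z^2/\lambda . \tag{3.6}
$$

Define the averaged stress and the averaged operator by

$$
\Sigma(r):=\kappa\sum_{j=1}^2\alpha_j^2\,\chi(\ell_j\cdot r)\,\ell_j\otimes\ell_j,\qquad
\mathcal G(r):=-\Delta r+(m+r)\cdot\nabla r+\nabla\cdot\Sigma(r)-f_0 .
$$

**Theorem 3.4.** *For all $r\in V$,*

$$
\big|\mathcal F(W[r]+r)-\mathcal G(r)\big|_{-1}\lesssim\kappa\lambda^{-1/4}X=\kappa^{-1}X .
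$$

*Proof.* Write $W=W[r]$. By (2.5), the difference is $E_1+E_2+E_3$, where

$$
\begin{aligned}
E_1&=W\cdot\nabla r,\\
E_2&=(-\Delta+m\cdot\nabla)(W-W_0)+r\cdot\nabla W,\\
E_3&=\nabla\cdot\big(W\otimes W-W_0\otimes W_0-\Sigma(r)\big).
\end{aligned}
$$

**Step 1.** For each component, $W\cdot\nabla r_l=\nabla\cdot(\psi[B]\times\nabla r_l)$. Since $\|\psi[B]\|_{0,\infty}\lesssim A/\lambda$, we get $|E_1|_{-1}\lesssim(A/\lambda)X$.

**Step 2.** We have $|\lambda\ell_j|^2=\lambda\,\ell_j\cdot m=2\lambda^2$. Therefore (3.2) implies

$$
(-\Delta+m\cdot\nabla)\psi[D]+r\cdot\nabla\psi[B]=\psi[Z],\qquad Z_j:=-2\mathrm i\lambda\,\ell_j\cdot\nabla D_j .
$$

Taking the curl and using $\nabla\cdot r=0$, we find

$$
E_2=\operatorname{curl}\psi[Z]-\sum_{l=1}^3\partial_l\big(\nabla r_l\times\psi[B]\big).
$$

By (3.3), $\|Z_j\|_0\lesssim X$. Hence $|E_2|_{-1}\lesssim(A/\lambda)X$.

**Step 3.** Split $\operatorname{curl}\psi[B]=U[B]+U'[B]$, where

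$$
U[B]=A\operatorname{Re}\sum_jB_jh_je^{\mathrm i\lambda\ell_j\cdot x},\qquad
U'[B]=\frac A{\sqrt2\,\lambda}\operatorname{Re}\sum_j\nabla B_j\times h_j\,e^{\mathrm i\lambda\ell_j\cdot x}.
$$

The part of $W\otimes W-W_0\otimes W_0$ that contains $U'$ is bounded pointwise by

$$
C\frac{A^2}\lambda\big(|D|+|\nabla D|\big)+C\frac{A^2}{\lambda^2}|\nabla D|^2 .
$$

By (3.3), its $L^2$ norm is $O(\kappa X/\lambda)$.

For the remaining part, put $\ell_{-j}=-\ell_j$, $h_{-j}=\bar h_j$, $B_{-j}=\bar B_j$ and $\alpha_{-j}=\alpha_j$. Then

$$
U[B]\otimes U[B]-U[\alpha]\otimes U[\alpha]=\frac{A^2}8\sum_{j,l\in\{\pm1,\pm2\}}(B_jB_l-\alpha_j\alpha_l)\,H_{jl}\,e^{\mathrm i\lambda(\ell_j+\ell_l)\cdot x},
$$

where $H_{jl}=h_j\otimes h_l+h_l\otimes h_j$.

By (2.4), the four fields $h_je^{\mathrm i\ell_j\cdot x}$ are eigenfields of the curl with the same eigenvalue. Any two such fields $v,v'$ satisfy $v\cdot\nabla v'+v'\cdot\nabla v=\nabla(v\cdot v')$. Consequently,

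$$
H_{jl}(\ell_j+\ell_l)=(h_j\cdot h_l)(\ell_j+\ell_l).
$$

Also $\|\nabla(B_jB_l-\alpha_j\alpha_l)\|_0\lesssim X/\lambda$. By Lemma 3.3, the terms with $l\ne-j$ contribute $O(A^2X/\lambda^2)=O(\kappa X/\lambda)$ to $|E_3|_{-1}$.

The terms with $l=-j$ add up to

$$
\frac{A^2}2\sum_{j=1}^2\big(|B_j|^2-\alpha_j^2\big)\big(I-\tfrac12\ell_j\otimes\ell_j\big).
$$

The multiple of $I$ gives a gradient. If $B_j$ is replaced by $\alpha_j\rho(\ell_j\cdot r)$, the rest is exactly $\Sigma(r)$. By (3.4), this replacement has $L^2$ error $O(A^2\lambda^{-5/4}X)=O(\kappa\lambda^{-1/4}X)$.

Since $A/\lambda\lesssim\kappa\lambda^{-1/4}$, the three steps prove the theorem. ∎

**Theorem 3.5 (Global stability).** *If $|\mathcal F(W[r]+r)|_{-1}\le1$, then $|r|_1\lesssim P$.*

*Proof.* Put $z_j=\ell_j\cdot r$. The function $\chi(z_j)\,\ell_j\cdot\nabla z_j$ is a directional derivative, so its integral vanishes. By (2.3) and (3.6),

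$$
|(\Sigma(r),\nabla r)|=\Big|\int_\Omega\kappa(\alpha_1^2-1)\,\chi(z_1)\,\ell_1\cdot\nabla z_1\Big|\lesssim\Lambda^{-1}X^2 .
$$

Testing $\mathcal G(r)$ with $r$ and applying Theorem 3.4, we obtain

$$
X^2\le(1+P)X+C(\Lambda^{-1}+\kappa^{-1})X^2 .
$$

The last term is absorbed when $\Lambda_0$ is large. ∎

The bound is independent of $\kappa$, so the dispersion of strength $\kappa$ dominates every possible solution.

## 4. A priori error estimates

### 4.1. Reduction to three families of shear flows

Define

$$
\begin{aligned}
\mathcal Lr&:=-\Delta r+m\cdot\nabla r+\kappa\sum_{j=1}^2\ell_j\,(\ell_j\cdot\nabla)(\ell_j\cdot r),\\
\mathcal H(r)&:=r\cdot\nabla r+\ell_1\,(\ell_1\cdot\nabla)(\beta\,\ell_1\cdot r)-f_0 .
\end{aligned}
$$

We have $\kappa\alpha_1^2=\kappa+\beta+\beta^2/(4\kappa)$. For $|r|_1,|r'|_1\lesssim P$, Theorem 3.4, (3.6) and (2.1) therefore give

$$
|\mathcal F(W[r]+r)-\mathcal Lr-\mathcal H(r)|_{-1}\lesssim P^2/\kappa,\qquad
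|\mathcal H(r)-\mathcal H(r')|_{-1}\lesssim P\,|r-r'|_1 . \tag{4.1}
$$

Let $V^0\subset V$ be the space of fields

$$
q=\big(c(x_2)+b(s),\ a(x_1)+b(s),\ w(s)\big), \tag{4.2}
$$

where $a,b,c,w$ are periodic $H^1$ functions of one variable with zero mean. Let $\Pi$ be the orthogonal projection onto $V^0$, and put $Q=I-\Pi$. Both are Fourier multipliers.

**Lemma 4.1.** *The operator $\mathcal L$ commutes with $\Pi$ and equals $-\Delta$ on $V^0$. It satisfies $|\mathcal L^{-1}g|_1\le|g|_{-1}$. For $|r|_1\lesssim P$,*

$$
|\mathcal L^{-1}Q\mathcal H(r)|_1\lesssim\kappa^{-1/4}P^2=P^{-14}. \tag{4.3}
$$

*Proof.* On $\xi^\perp$, the symbol of $\mathcal L$ is $|\xi|^2+\mathrm iS(\xi)$. Here $S(\xi)$ is the compression to $\xi^\perp$ of the real symmetric matrix

$$
2\lambda\xi_3I+\kappa\sum_j(\ell_j\cdot\xi)\,\ell_j\otimes\ell_j .
$$

This proves the bound for $\mathcal L^{-1}$.

If $\xi_3\ne0$ and $|\xi|^2\le\kappa$, the eigenvalues of $S(\xi)$ have modulus at least $2\lambda-6\kappa^{3/2}\ge\kappa$.

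If $\xi_3=0$, then $S(\xi)$ has eigenvectors $(-\xi_2,\xi_1,0)$ and $e_3$, with respective eigenvalues

$$
\kappa\,\frac{\xi_1\xi_2(\xi_1+\xi_2)}{|\xi|^2}\qquad\text{and}\qquad\kappa(\xi_1+\xi_2).
$$

Among these modes, those with eigenvalue zero span exactly $V^0$. The other eigenvalues have modulus at least $\kappa/4$. Indeed, if the integers $|\xi_1|$, $|\xi_2|$, $|\xi_1+\xi_2|$ are nonzero, the largest is at least $|\xi|/\sqrt2$, and the second is at least half of the largest.

Thus, on the range of $Q$, the eigenvalues of the symbol have modulus $\gtrsim|\xi|^2+\kappa\ge\kappa^{1/4}|\xi|^{3/2}$. It follows that $|\mathcal L^{-1}Qg|_1\lesssim\kappa^{-1/4}|Qg|_{-1/2}$. Finally, $Qf_0=0$, so (2.1) and (2.3) give $|Q\mathcal H(r)|_{-1/2}\lesssim P^2$. ∎

### 4.2. The reduced equation

For $q\in V^0$, put $\mathcal F_0(q):=-\Delta q+\Pi\mathcal H(q)$. For $y\in\mathbb R^n$, let $q[y]$ be the field (4.2) with

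$$
b=2\sum_{j=1}^nj(Gy)_j\sin js,\qquad w=2b,
$$

$$
c=2F\sum_{j=1}^n\Phi_j(y)\cos jx_2,\qquad a=-2F\sum_{j=1}^n(Gy)_j\Phi_j(y)\cos jx_1 .
$$

The functions $\phi(z)$ and $z\phi(z)$ are bounded and Lipschitz. Hence

$$
Y(q[y])=\Phi(y),\qquad|q[y]-q[y']|_1\lesssim\Lambda P\,|y-y'|_\infty, \tag{4.4}
$$

and $|q[y]|_1\lesssim P$ when $|y|_\infty\le1$.

**Lemma 4.2.** *If $y=\Phi(y)$, then $\mathcal F_0(q[y])=0$. Conversely, if $q\in V^0$ and $|q|_1\lesssim P$, then*

$$
|q-q[Y(q)]|_1\lesssim P\,|\mathcal F_0(q)|_{-1}.
$$

*Proof.* Put $\varepsilon=|\mathcal F_0(q)|_{-1}$ and $y=Y(q)$. We test with each family in (4.2).

First take the test field $(\tilde b(s),\tilde b(s),\tilde w(s))$. The convection term is

$$
-\int_\Omega(c-a)\big[(a+c+2b)\,\tilde b'+w\,\tilde w'\big].
$$

It vanishes, because $(c-a)(a+c)=c^2-a^2$, and any two of $x_1,x_2,s$ are independent coordinates on the two-dimensional torus.

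The function $\beta$ has zero mean in $x_2$ at fixed $s$. Therefore

$$
\int_\Omega\beta\,(c+b+w)(\tilde b'+\tilde w')=\int_\Omega\Gamma\,(\tilde b'+\tilde w'),\qquad\Gamma(s):=8\sum_{j=1}^nj^2(Gy)_j\cos js .
$$

The residual on this test field is thus

$$
\int_\Omega(4b'-\Gamma)\,\tilde b'+(2w'-\Gamma)\,\tilde w' . \tag{4.5}
$$

So $b$ and $w$ differ from the corresponding components of $q[y]$ by $O(\varepsilon)$ in $H^1$.

Next let $a_j,b_j,c_j$, for $j\ge1$, be the Fourier coefficients, and put $z_j=\mathrm ib_j/j$. Set $z_j^*=(Gy)_j$ and $F_j=F$ for $j\le n$, and $z_j^*=F_j=0$ for $j>n$. We have just shown that $\sup_j|z_j-z_j^*|\lesssim\varepsilon$.

On the test fields $\tilde c(x_2)e_1$ and $\tilde a(x_1)e_2$, the term containing $\beta$ vanishes. The convection terms are $-\int ab\,\tilde c'$ and $-\int cb\,\tilde a'$. In Fourier variables, this gives

$$
c_j-\bar z_ja_j=F_j+g_j/j^2,\qquad a_j+z_jc_j=g_j'/j^2, \tag{4.6}
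$$

where $g_j,g_j'$ are the coefficients of the residual. They satisfy $\sum_jj^{-2}(|g_j|^2+|g_j'|^2)\lesssim\varepsilon^2$.

The coefficients of $q[y]$ are

$$
c_j^*=\frac{F_j}{1+(z_j^*)^2},\qquad a_j^*=-z_j^*c_j^* .
$$

They solve (4.6) with $z_j^*$ in place of $z_j$ and with zero residual. The matrix of that system is the identity plus a skew-Hermitian matrix, so its inverse has norm at most one. Consequently,

$$
|(c_j-c_j^*,\,a_j-a_j^*)|\le|z_j-z_j^*|\,|(c_j,a_j)|+j^{-2}|(g_j,g_j')| .
$$

Multiplying by $j$ and summing the squares proves the estimate.

Finally, if $y=\Phi(y)$, then $Y(q[y])=y$. The residuals in (4.5) and (4.6) therefore vanish at $q[y]$. ∎

**Theorem 4.3.** *If $u\in V$ and $|\mathcal F(u)|_{-1}\le2P^{-12}$, there is $y\in\mathbb R^n$ such that*

$$
|y-\Phi(y)|_\infty+\|u-W_0-q[y]\|_{0,4}\lesssim P^{-10},\qquad|Y(u)-y|_\infty\lesssim P^{-12}.
$$

*Proof.* By Lemma 3.2 and Theorem 3.5, we can write $u=W[r]+r$ with $|r|_1\lesssim P$. By (4.1),

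$$
|\mathcal Lr+\mathcal H(r)|_{-1}\lesssim P^{-12}.
$$

Put $q=\Pi r$ and $y=Y(q)$. Applying $\mathcal L^{-1}Q$ and Lemma 4.1 gives $|r-q|_1\lesssim P^{-12}$. Applying $\Pi$ and (4.1) then gives $|\mathcal F_0(q)|_{-1}\lesssim P^{-11}$.

Lemma 4.2 yields $|q-q[y]|_1\lesssim P^{-10}$. Applying $Y$ and using (4.4), we get $|y-\Phi(y)|_\infty\lesssim P^{-10}$.

By (3.5), $\|u-W_0-q\|_{0,4}\lesssim P^{-12}$. Also $Y(W_0)=0$, since $W_0$ has zero mean in $x_3$. The remaining estimates follow. ∎

Since $\Phi$ is $\Lambda$-Lipschitz, this proves Theorem 2.4(i).

## 5. Existence and uniqueness near each fixed point

We now prove Theorem 2.4(ii). Assume that $G$ is $\Lambda$-regular. For each fixed point $y^*$ of $\Phi$, define

$$
\mathcal O(y^*):=\{u\in V:\ \|u-W_0-q[y^*]\|_{0,4}<P^{-8}\}.
$$

By (4.4), the centres of two different sets are at $L^4$ distance at least $F/\Lambda\ge3$. Theorem 4.3, regularity and (4.4) place every $u$ with $|\mathcal F(u)|_{-1}\le2P^{-12}$ within $C\Lambda^2P^{-9}<P^{-8}$ of a centre. Thus

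$$
|\mathcal F(u)|_{-1}\le2P^{-12}\quad\Longrightarrow\quad u\in\mathcal O(y^*)\ \text{ for exactly one }y^*. \tag{5.1}
$$

### 5.1. Uniqueness result

**Lemma 5.1.** *If $|g|_{-1}\le P^{-12}$, then each $\mathcal O(y^*)$ contains at most one solution of $\mathcal F(u)=g$, and that solution is nonsingular.*

*Proof.* Let $u\in\mathcal O(y^*)$ be a solution. Suppose that $0\ne v\in V$, and that either $u+v$ is another solution in $\mathcal O(y^*)$, or $\mathcal F'(u)v=0$. Since $\mathcal F$ is quadratic, we have in the respective cases

$$
\mathcal F(u+\tau v)=g+(\tau^2-\tau)\,v\cdot\nabla v,\qquad\mathcal F(u+\tau v)=g+\tau^2\,v\cdot\nabla v .
$$

Choose $\tau=P^{-6}/\|v\|_{0,4}$. In the first case $\tau\ge1$. In both cases, (2.1) gives $|\mathcal F(u+\tau v)|_{-1}\le2P^{-12}$.

By (5.1) and the separation of the centres, $u+\tau v\in\mathcal O(y^*)$. This implies $P^{-6}<2P^{-8}$, a contradiction. ∎

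### 5.2. Existence result

**Lemma 5.2.** *If $|g|_{-1}\le P^{-12}$, then each $\mathcal O(y^*)$ contains a solution of $\mathcal F(u)=g$.*

*Proof.* Put

$$
q=q[y^*],\qquad r=q-\mathcal L^{-1}Q\mathcal H(q),\qquad u_0=W[r]+r .
$$

By (4.3), $|r-q|_1\lesssim P^{-14}$. By Lemma 4.2, $\mathcal Lr+\mathcal H(r)=\mathcal H(r)-\mathcal H(q)$. Hence (4.1) gives $|\mathcal F(u_0)|_{-1}\le CP^{-13}\le P^{-12}$, and (3.5) gives $u_0\in\mathcal O(y^*)$.

Let $g_\tau=(1-\tau)\mathcal F(u_0)+\tau g$. Consider the set of $\tau\in[0,1]$ for which $\mathcal F(u)=g_\tau$ has a solution in $\mathcal O(y^*)$. This set contains $0$. It is open by Lemma 5.1 and the implicit function theorem.

It is also closed. Indeed, the solutions satisfy $|u|_1\le|f+g_\tau|_{-1}$, so a subsequence converges weakly in $V$ and strongly in $L^4$ to a solution. By (5.1) and the separation of the centres, the limit lies in $\mathcal O(y^*)$. Therefore the set is $[0,1]$. ∎

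These two lemmas and (5.1) complete the proof of Theorem 2.4.

## 6. Complexity results

Given an integer matrix $G$ and an admissible $\Lambda$, put $R=\lambda^2$. Round the force (2.5) to a force $f^\circ\in V_R$ with rational coefficients and $\|f-f^\circ\|_0\le1/R$. Then $(R,m,f^\circ)$ is an instance of SNS in our units, and it is computable in time polynomial in $\Lambda$. We call it the *instance of $G$*. Since $2/R\le P^{-12}$, Theorem 2.4 covers both the rounding and the tolerance of SNS.

### 6.1. Proof of Theorem 2.1

**Step 1: a network for Pure-Circuit.** Assign a component of $y$ to each node. For a NOR gate with inputs $i,j$ and output $k$, use the equation

$$
y_k=\phi\big(100(y_i+y_j)\big).
$$

For a PURIFY gate with input $i$ and outputs $j,k$, add two components $j',k'$ and use

$$
y_{j'}=\phi(100y_i),\quad y_{k'}=\phi(1500y_i),\quad y_j=\phi(100y_{j'}),\quad y_k=\phi(100y_{k'}).
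$$

This defines $G$, with $\|G\|\le1500$.

Suppose $|y-\Phi(y)|_\infty\le10^{-6}$, so that all components are at least $-10^{-6}$. Read a component as $0$ if it is at most $5\cdot10^{-4}$, as $1$ if it is at least $1/2$, and as $\perp$ otherwise.

At a NOR gate, two inputs $0$ give an argument of modulus at most $0.1$, and hence the output $1$. An input $1$ gives an argument of at least $49.99$, and hence the output $0$.

On either branch of a PURIFY gate, let $z$ be the first argument, namely $100y_i$ or $1500y_i$.

- If $|z|\le0.9$, the added component exceeds $1/2$, and the output is $0$.
- If $z\ge11$, the added component has modulus at most $0.0083$, and the output is $1$.

Inputs $0$ and $1$ are therefore copied to both outputs. For an arbitrary input, either $y_i\le0.009$ and the first output is $0$, or $1500y_i>13$ and the second output is $1$. Thus $y$ solves the Pure-Circuit instance.

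**Step 2: hardness.** Take the instance of $G$ with $\Lambda=\max\{\Lambda_0,n,1500\}$. If $u$ solves SNS, Theorem 2.4(i) shows that Step 1 applies to $Y(u)$.

If instead $v$ is within $L^2$ distance $1$ of a field with residual at most $1/R$, then

$$
|Y(v)-\Phi(Y(v))|_\infty\le P^{-9}+(1+\Lambda)/F\le10^{-7}. \tag{6.1}
$$

So Step 1 applies to $Y(v)$ as well. Both hardness claims follow from (C2).

**Step 3: membership.** Consider any instance. Let $J=C_0R^{10}$, with a large absolute integer $C_0$. On $V_J$, define

$$
T(u):=\theta(u)\,(-\Delta+m\cdot\nabla)^{-1}P_J(f-u\cdot\nabla u),
$$

$$
\theta(u):=\max\big\{0,\min\{1,\,5-R^{-4}|u|_1^2\}\big\}.
$$

Extend $T$ to all arrays of Fourier coefficients with $|\xi|\le J$ by first applying the rational projection onto $V_J$. This map is exactly computable in polynomial time. It vanishes for $|u|_1^2\ge5R^4$, so its range and its Lipschitz constant are polynomially bounded. It therefore maps a suitable cube into itself.

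By (C1), it is a PPAD problem to find $u\in V_J$ with

$$
\big|(-\Delta+m\cdot\nabla)(u-T(u))\big|_{-1}\le1/(2R).
$$

Testing this expression with $u$ gives $|u|_1\le R^2+1\le2R^2$. Hence $\theta(u)=1$ and $|P_J\mathcal F(u)|_{-1}\le1/(2R)$. By (2.1),

$$
|(I-P_J)\mathcal F(u)|_{-1}\le CJ^{-1/2}R^4\le1/(2R).
$$

Thus $u$ solves SNS. ∎

### 6.2. Proof of Theorem 2.2

Let $S_1,\dots,S_p$ be the given subsets of the set $E$. Put $N=p+|E|$ and $M=C_1N$, with a large absolute integer $C_1$. Consider the network with components $y_0$, $y_i$ for $1\le i\le p$, and $y_e$ for $e\in E$:

$$
y_0=\phi(0),\qquad y_e=\phi\Big(\sum_{i:\,e\in S_i}y_i-y_0\Big),\qquad
y_i=\phi\Big(M\Big(y_0-y_i+\sum_{e\in E}(y_0-y_e)\Big)\Big).
$$

Theorem 2.2 follows by applying Theorem 2.4(ii) to the instance of this network, with $\Lambda=M^{10}$, once we prove the next lemma.

**Lemma 6.1.** *The network has exactly $1+2^t\mathcal C$ fixed points and is $M^{10}$-regular.*

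*Proof.* **Step 1: elimination.** For $\bar y=(y_1,\dots,y_p)$, define

$$
L_e=\sum_{i:\,e\in S_i}y_i-1,\qquad d=\sum_{e\in E}\frac{L_e^2}{1+L_e^2},\qquad
\pi_i=y_i\big(1+M^2(1-y_i+d)^2\big)-1 .
$$

The fixed points correspond to the common zeros of the $\pi_i$.

Suppose $\varepsilon:=|y-\Phi(y)|_\infty\le M^{-10}$. Since $\phi$ is $1$-Lipschitz with values in $(0,1]$, we have

$$
|y_0-1|\le\varepsilon,\quad|y_e-\phi(L_e)|\le2\varepsilon,\quad-\varepsilon\le y_i\le1+\varepsilon,\quad|\pi_i|\lesssim M^6\varepsilon . \tag{6.2}
$$

**Step 2: localization.** If $2M^{-2}\le y_i\le1-2M^{-2}$, then $d\ge0$ implies

$$
\pi_i\ge(1-y_i)\big(M^2y_i(1-y_i)-1\big)\ge M^{-2}.
$$

This contradicts (6.2). Hence $\bar y=\sigma+M^{-2}\zeta$, with $\sigma\in\{0,1\}^p$ and $|\zeta|_\infty\le2$.

If $\sigma$ does not select an exact cover, then $d(\sigma)\ge1/2$, and so $d(\bar y)\ge2/5$. In that case $\sigma_i=1$ would give $\pi_i>1$. Therefore either $\sigma=0$, or $\sigma$ selects an exact cover.

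**Step 3: the local systems.** We expand on the box $|\zeta|_\infty\le2$. The remainders below are estimated together with their Jacobians in $\zeta$, in the maximum norm.

If $\sigma=0$, then $d=|E|/2+O(NM^{-2})$. With $\mu=(1+|E|/2)^{-2}$, we get

$$
\mu\pi_i=\zeta_i-\mu+O(N^2M^{-2}).
$$

If $\sigma$ selects an exact cover, then $d=O(N^2M^{-4})$, and

$$
\pi_i=\zeta_i-1+O(N^2M^{-2})\quad\text{if }\sigma_i=0,
$$

$$
M^2\pi_i=\zeta_i(1+\zeta_i)+O(N^2M^{-2})\quad\text{if }\sigma_i=1 .
$$

Call the rescaled system $H$ and its leading part $H_0$. For large $C_1$, they differ by at most $1/200$ in $C^1$. The map $H_0$ has one zero when $\sigma=0$. It has $2^t$ zeros for each exact cover, since a cover consists of $t$ sets. At each zero, its Jacobian is diagonal with entries $\pm1$.

On the cube of radius $1/8$ about such a zero, the Jacobian of $H$ differs from that diagonal matrix by at most $1/2$. The contraction principle gives exactly one zero $\zeta^*$ of $H$ in the cube, and there

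$$
|\zeta-\zeta^*|_\infty\le2|H(\zeta)|_\infty .
$$

Outside these cubes, $|H|_\infty\ge7/64-1/200>1/10$.

This proves the count, and shows that distinct fixed points are at least $M^{-2}/2$ apart. Finally, (6.2) gives $|H(\zeta)|_\infty\lesssim M^8\varepsilon$. Hence $\bar y$ is within $CM^6\varepsilon$ of a common zero, and $y$ is within $CM^7\varepsilon\le M^{10}\varepsilon$ of a fixed point. ∎

## 7. Application to the HDG scheme

Theorem 2.1 does not refer to any discretization. We now show that the difficulty is present in the nonlinear HDG equations themselves.

Fix a degree $k\ge1$ and a shape-regular, quasi-uniform family of periodic tetrahedral meshes $\mathcal T_h$. Constants in this section may depend on these choices. The brackets $\langle\cdot,\cdot\rangle$ denote integration over all element boundaries.

Let $\boldsymbol W_h$ consist of the pairs $\mathcal V_h=(v_h,\hat v_h)$ of element and face polynomials of degree $k$ such that $v_h\in H(\mathrm{div})$, $\nabla\cdot v_h=0$ and $\int_\Omega v_h=0$. The forms of [3] are

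$$
\begin{aligned}
(K_h\mathcal V_h,\mathbb G)&=(\nabla_hv_h,\mathbb G)+\langle\hat v_h-v_h,\mathbb Gn\rangle,\\
s_h(\mathcal U_h,\mathcal V_h)&=\langle h_E^{-1}(u_h-\hat u_h),v_h-\hat v_h\rangle,\\
2b_h(\mathcal W_h;\mathcal U_h,\mathcal V_h)&=(w_h\cdot\nabla_hu_h,v_h)-(w_h\cdot\nabla_hv_h,u_h)+\langle\hat w_h\cdot n,\ \hat u_h\cdot v_h-\hat v_h\cdot u_h\rangle .
\end{aligned}
$$

Here $K_h\mathcal V_h$ and $\mathbb G$ are piecewise polynomial tensors of degree $k-1$ or $k$. With $\mathcal W_h=(m+u_h,m+\hat u_h)$, the scheme seeks $\mathcal U_h\in\boldsymbol W_h$ such that

$$
(K_h\mathcal U_h,K_h\mathcal V_h)+s_h(\mathcal U_h,\mathcal V_h)+b_h(\mathcal W_h;\mathcal U_h,\mathcal V_h)=(f,v_h)\qquad\forall\,\mathcal V_h\in\boldsymbol W_h . \tag{7.1}
$$

**Theorem 7.1.** *Consider an instance of SNS with $R$ sufficiently large. If $h\le R^{-66}$ and $J=R^{24}$, then every solution of (7.1) satisfies $|\mathcal F(P_Ju_h)|_{-1}\le1/R$. Consequently, on such meshes of polynomial size, it is PPAD-hard to compute a piecewise polynomial within $L^2$ distance $1$ of the velocity of some discrete solution.*

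*Proof.* **Step 1: stability.** Testing with $\mathcal U_h$, and using the norm equivalence of [3] and the discrete Sobolev inequality [6], we obtain

$$
\|\nabla_hu_h\|_0+h^{-1/2}\|u_h-\hat u_h\|_{\partial\mathcal T_h}+\|u_h\|_{0,6}\lesssim R^2 .
$$

Nodal averaging [12, 13] gives a continuous field $u_c$ with $\|\nabla u_c\|_0+h^{-1}\|u_h-u_c\|_0\lesssim R^2$. Since $Jh\le1$, the field $u=P_Ju_h$ satisfies $|u|_1\lesssim R^2$ and $\|u-u_h\|_0\lesssim R^2/J$. Interpolation with $L^6$ gives

$$
\|u-u_h\|_{0,4}\lesssim J^{-1/4}R^2 . \tag{7.2}
$$

**Step 2: consistency.** For $\varphi\in V_J$, let $\mathcal V_h\in\boldsymbol W_h$ consist of its Raviart–Thomas interpolant and its $L^2$ projection on the faces. As in [3], $K_h\mathcal V_h$ is the elementwise $L^2$ projection of $\nabla\varphi$. The pointwise interpolation errors are $O(h^2\|\varphi\|_{C^2})$ for values and $O(h\|\varphi\|_{C^2})$ for gradients. Integration by parts gives

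$$
(K_h\mathcal U_h,K_h\mathcal V_h)+s_h(\mathcal U_h,\mathcal V_h)=-(u_h,\Delta\varphi)+O(hR^2\|\varphi\|_{C^2}).
$$

Since $w_h$ is divergence-free with continuous normal component, it also gives

$$
b_h(\mathcal W_h;\mathcal U_h,(\varphi,\varphi))=-(w_h\cdot\nabla\varphi,u_h)+\tfrac12\langle(\hat u_h-u_h)\cdot n,(\hat u_h-u_h)\cdot\varphi\rangle .
$$

The last term is $O(hR^4\|\varphi\|_{C^2})$. By the discrete trace inequality, replacing $(\varphi,\varphi)$ by $\mathcal V_h$ causes an error of the same order. Hence

$$
\big|(u_h,\Delta\varphi)+((m+u_h)\cdot\nabla\varphi,u_h)+(f,\varphi)\big|\lesssim hR^4\|\varphi\|_{C^2}\lesssim hR^4J^{5/2}|\varphi|_1 .
$$

**Step 3: the residual.** In the linear terms, $u_h$ may be replaced by $u$ without error. For the quadratic term we use (7.2), and for the frequencies above $J$ we use (2.1). This yields

$$
|\mathcal F(u)|_{-1}\lesssim R^4\big(hJ^{5/2}+J^{-1/4}\big)\lesssim R^{-2},
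$$

which proves the first claim.

For the instances of Section 6.1, we have $Y(u_h)=Y(P_Ju_h)$. So (6.1) holds for every $v$ within $L^2$ distance $1$ of $u_h$. Computing $Y(v)$ to a fixed accuracy then solves the Pure-Circuit instance. ∎
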